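\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\pf}{\par\smallskip\noindent{\it Proof: }}
\newcommand{\pff}{\hspace*{\fill}$\Box$\par\medskip}

\newtheorem{defi}{Definition}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lemm}[defi]{Lemma}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{coro}[defi]{Corollary}

\title{NON-HILBERTIAN BANACH SPACES\\ ARE ERGODIC}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}{\em We prove that $E_0$ is Borel reducible to the relation of isomorphism between the subspaces of any separable Banach space which is not isomorphic to a Hilbert space. This was conjectured by V. Ferenczi and C. Rosendal. It follows that such a space has exactly continuum many subspaces up to isomorphism, which answers questions of G. Godefroy and W.B. Johnson. We also show that a non-Hilbertian space which embeds into all its non-Hilbertian subspaces has a non-Hilbertian subspace with an unconditional basis.}
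\end{abstract}

G. Godefroy asked how many isomorphism classes can occur among the subspaces of a separable Banach space which is not isomorphic to $\ell_2$. (Spaces and subspaces are real, closed and infinite-dimensional unless we say otherwise.) There are at most continuum many. There are at least two, by the solution of the homogeneous space problem due to Gowers \cite{G}, Gowers and Maurey \cite{GM}, and Komorowski and Tomczak-Jaegermann \cite{KT1}. Even W.B. Johnson's question, whether the number can be exactly two, is recorded as open in \cite{CRF}. We shall prove that the number is always the continuum. We obtain this in the stronger form conjectured by Ferenczi and Rosendal \cite{FR}, which is expressed by means of Borel reducibility.

\begin{defi}
Let $E$ and $F$ be equivalence relations on standard Borel spaces $\Omega$ and $\Omega'$. A Borel reduction of $E$ to $F$ is a Borel map $f:\Omega\to\Omega'$ such that $\alpha E\beta$ if and only if $f(\alpha)Ff(\beta)$.
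\end{defi}

Two sequences in $\{0,1\}^{\N}$ are $E_0$-related if they differ in finitely many places. The relation $E_0$ has continuum many classes and has no Borel reduction to equality on $\R$. The set of subspaces of a separable Banach space $X$ is a standard Borel space for the Effros structure, which is generated by the sets $\{Y: Y\cap O\neq\emptyset\}$ with $O\subset X$ open; see \cite{Ke}. Following \cite{FR}, we call $X$ {\em ergodic} if there is a Borel reduction of $E_0$ to isomorphism on this set. A space containing an isomorphic copy of an ergodic space is ergodic. A space is {\em Hilbertian} if it is isomorphic to a Hilbert space.

\bigskip

Ferenczi and Rosendal \cite{FR} proved that a space with fewer than continuum many subspaces up to isomorphism has a minimal subspace. They also proved that a non-ergodic space has a subspace with an unconditional basis which contains a complemented copy of each of its block-subspaces, and they conjectured that every non-ergodic separable space is Hilbertian. Ferenczi \cite{F} then showed that non-ergodic spaces have minimal subspaces. Ergodicity is known for hereditarily indecomposable spaces (Rosendal \cite{Ro}), for $c_0$ and $\ell_p$, $p<2$ (Ferenczi and Galego \cite{FG}), for non-Hilbertian asymptotically Hilbertian spaces (Anisca \cite{A2}), and for non-Hilbertian Orlicz sequence spaces and Kalton--Peck spaces (de Rancourt and Kurka \cite{RK}). The cases of spaces with a symmetric basis and of general twisted Hilbert spaces are left open in \cite{RK}.

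The strongest general results are those of Cuellar Carrera \cite{C} and of Cuellar Carrera, de Rancourt and Ferenczi \cite{CRF}, and our proof starts from them. A space is {\em near Hilbert} if it has type $p$ and cotype $q$ for all $p<2<q$. It is {\em $d_2$-minimal} if it is non-Hilbertian and embeds isomorphically into each of its non-Hilbertian subspaces. This property is invariant under isomorphism and passes to non-Hilbertian subspaces.

\begin{theo}\label{cuellar}
{\rm (\cite{C})} A non-ergodic separable Banach space is near Hilbert.
\end{theo}

\begin{theo}\label{crf}
{\rm (\cite{CRF})} Let $X$ be a separable non-Hilbertian Banach space.

(i) If $X$ is not ergodic, then it has a $d_2$-minimal subspace.

(ii) $X$ has a non-Hilbertian subspace which either has an unconditional finite-dimensional decomposition, or contains no topological direct sum of two non-Hilbertian subspaces.
\end{theo}

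Our main result, Theorem \ref{main}, is the conjecture of Ferenczi and Rosendal. By the results above, what has to be shown is that $d_2$-minimal near Hilbert spaces are ergodic. We first prove that certain operators have non-Hilbertian approximate eigenspaces (Theorem \ref{eigen}). For $d_2$-minimal spaces this excludes the second alternative of Theorem \ref{crf}(ii) and leads to an unconditional basis (Corollary \ref{sum}, Theorem \ref{uncond}). A second use of Theorem \ref{eigen} produces arrays of disjoint vectors which are Euclidean in one direction and far from Euclidean in the other (Propositions \ref{rows} and \ref{arrays}). From these arrays we build finite-dimensional spaces whose structure determines the cross-ratio of four lines in the plane (Lemma \ref{rigid} to Proposition \ref{factor}). Varying the cross-ratios gives the reduction of $E_0$ (Theorem \ref{minerg}).

\bigskip

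We write $[n]=\{1,\ldots,n\}$. The letter $\varepsilon$, with indices, denotes independent symmetric random signs. An operator $T$ is a {\em $C$-embedding} if $\|x\|\leq\|Tx\|\leq C\|x\|$ for all $x$. For a finite-dimensional space $E$, let $d(E)$ be its Banach--Mazur distance to the Euclidean space of the same dimension. A space is Hilbertian if and only if $d$ is bounded on its finite-dimensional subspaces.

We use two standard facts. First, for each $r$ there is a constant $c(r)$ such that two subspaces of the same codimension at most $r$ in a Banach space are $c(r)$-isomorphic, and such that
\begin{equation}\label{codim}
d(E)\leq c(r)\,d(E')\quad\mbox{whenever } E'\subset E \mbox{ and } \dim E/E'\leq r .
\end{equation}
Second, by Mazur's lemma, for each finite-dimensional $E\subset X$ there is a finite-codimensional $X'\subset X$ such that
\begin{equation}\label{mazur}
\|x\|\leq 2\|x+y\|\qquad (x\in E,\ y\in X').
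\end{equation}
Thus if finite-dimensional spaces $E_1,E_2,\ldots$ are chosen one after the other, each inside a suitable finite-codimensional subspace determined by its predecessors, then all finite sums of vectors $x_k\in E_k$ satisfy
\begin{equation}\label{fdd}
\max_n\|x_n\|\leq 4\Big\|\sum_k x_k\Big\| .
\end{equation}

We begin with a uniformity lemma. It is modelled on Lemma 2 of \cite{FR} (see also \cite{CRF}), and we include the proof for completeness.

\begin{lemm}\label{uniform}
If $X$ is $d_2$-minimal, then there is a constant $C$ such that $X$ $C$-embeds into each of its non-Hilbertian subspaces.
\end{lemm}

\pf It suffices to find a non-Hilbertian $Y\subset X$ such that $X$ embeds with a uniform constant into the non-Hilbertian subspaces of $Y$, because $X$ is isomorphic to a subspace of $Y$. Suppose there is no such $Y$.

By minimality and the definition of $c(r)$, there are constants $c'(r)$ such that $X$ $c'(r)$-embeds into each of its subspaces of codimension at most $r$. Choose inductively non-Hilbertian subspaces $Y_1\supset Y_2\supset\cdots$ and finite-dimensional $E_n\subset Y_n$ so that $d(E_n)\geq n$ and $X$ does not $nc'(r_n)$-embed into $Y_n$, where $r_n=\dim(E_1+\cdots+E_{n-1})$. The closed span $Z$ of the $E_n$ is non-Hilbertian, so there is a $K$-embedding $T:X\to Z$ for some $K$. Since $Z\subset E_1+\cdots+E_{n-1}+Y_n$, the space $T^{-1}(Y_n)$ has codimension at most $r_n$. Hence $X$ $Kc'(r_n)$-embeds into $Y_n$, a contradiction for $n\geq K$. \pff

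\bigskip

Gowers and Maurey \cite{GM} used spectral theory to show that a hereditarily indecomposable space is not isomorphic to a proper subspace; see \cite{Ra} for an argument directly over the reals. The method gives subspaces on which an operator is close to a scalar, but these subspaces may be Hilbertian. To avoid this, we apply it in an auxiliary space which records only the failure of $X$ to be Hilbertian.

For a finite rank operator $B$ from $\ell_1$ into a Banach space, let $\gamma(B)$ be the infimum of $\|u\|$ over all $m$ and all operators $u:\ell_1\to\ell_2^m$ satisfying $\|Bz\|\leq\|uz\|_2$ for every $z$. This is the usual norm of factorization through a Hilbert space. We recall the properties that we need.

\begin{lemm}\label{gamma}
(i) If $\|Bz\|\leq\|B'z\|+\|B''z\|$ for all $z\in\ell_1$, then $\gamma(B)\leq\gamma(B')+\gamma(B'')$.

(ii) $\|B\|\leq\gamma(B)\leq d(B\ell_1)\|B\|$.

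(iii) If $Q$ is a quotient map of $\ell_1$ onto a finite-dimensional space $E$, then $\gamma(Q)=d(E)$.
\end{lemm}

\pf If $u',u''$ are admissible for $B',B''$ and have norms $s,t>0$, then
$$\|Bz\|\leq (s+t)^{1/2}\big(s^{-1}\|u'z\|_2^2+t^{-1}\|u''z\|_2^2\big)^{1/2}\leq (s+t)\|z\| ,$$
which gives (i). Part (ii) is immediate. If $u$ is admissible for $Q$, then $\inf\{\|uz\|_2: Qz=x\}$ is a Euclidean norm on $E$ lying between $\|x\|$ and $\|u\|\|x\|$. With (ii), this gives (iii). \pff

\begin{theo}\label{eigen}
Let $T:X\to X$ be an isomorphic embedding. Assume that there are $c>0$ and finite-dimensional subspaces $F_n\subset X$ such that $d(F_n)\to\infty$ and
$$\mathrm{dist}(x,TX)\geq c\|x\|\qquad (x\in F_n,\ n\in\N).$$
Then there is $\lambda>0$ such that, for every $\eta>0$, some non-Hilbertian subspace $Y\subset X$ satisfies $\|(T-\lambda)|_Y\|\leq\eta$.
\end{theo}

\pf Consider the vector space of sequences $(B_n)$ of finite rank operators from $\ell_1$ to $X$ such that
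$$\sup_n\gamma(B_n)<\infty\quad\mbox{and}\quad\|B_n\|\to0,$$
with the seminorm $\limsup_n\gamma(B_n)$. Let $\widehat X$ be the Banach space obtained by factoring out the kernel of the seminorm and completing. By Lemma \ref{gamma}(i), the map $(B_n)\mapsto(TB_n)$ induces an operator $\widehat T$ on $\widehat X$ which is bounded and bounded below.

This operator is not onto. Indeed, let $Q_n:\ell_1\to F_n$ be quotient maps and $A_n=Q_n/d(F_n)$. Then $\gamma(A_n)=1$ and $\|A_n\|\to0$. For any $(B_n)$ we have $\|(A_n-TB_n)z\|\geq c\|A_nz\|$, whence $\gamma(A_n-TB_n)\geq c$. So $(A_n)$ is at distance at least $c$ from the range of $\widehat T$.

Let $\lambda$ be the largest $s\geq0$ for which $\widehat T-s$ is not invertible; the set of these $s$ is compact and contains $0$. An operator which is bounded below and is a limit of invertible operators is invertible. Therefore $\widehat T-\lambda$ is not bounded below, and in particular $\lambda>0$. Put $U=T-\lambda$. Take approximate eigenvectors of $\widehat T$ represented by sequences, and normalize one suitable term of each. This gives finite rank operators $B_n:\ell_1\to X$ with
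\begin{equation}\label{approx}
\gamma(B_n)=1,\qquad \|B_n\|\to0,\qquad \gamma(UB_n)\to0 .
\end{equation}

We claim that $U$ is not bounded below on any finite-codimensional subspace. Otherwise there would be a finite rank projection $P$ and a constant $K$ with $\|x\|\leq K\|Ux\|+K\|Px\|$ for all $x$, and Lemma \ref{gamma} would give
$$1=\gamma(B_n)\leq K\gamma(UB_n)+K\,d(PX)\|P\|\|B_n\|\to0 .$$
By Kato's lemma (\cite{LT1}, Proposition 2.c.4), it follows that for each $\delta>0$ there is an infinite-dimensional subspace $Y_\delta$ on which $U$ has norm at most $\delta$.

Fix $0<\delta<1/4$, and let $B$ be one of the operators in (\ref{approx}) with $\|B\|\leq\delta$ and $\gamma(UB)<\delta^2$. Choose $u:\ell_1\to\ell_2^m$ with $\|u\|\leq1$ and $\|UBz\|\leq\delta^2\|uz\|_2$ for all $z$. Let $X'$ satisfy (\ref{mazur}) for the range of $B$. By Dvoretzky's theorem there is a $2$-embedding $V:\ell_2^m\to X'\cap Y_\delta$. We set
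$$B'=B+\delta Vu,\qquad E=B'\ell_1 .$$
By (\ref{mazur}), $\delta\|uz\|_2\leq\|B'z\|+\|Bz\|\leq3\|B'z\|$. Consequently
$$\|UB'z\|\leq\delta^2\|uz\|_2+2\delta^2\|uz\|_2\leq9\delta\|B'z\| .$$
On the other hand $\|B'\|\leq3\delta$ and $\gamma(B')\geq1-2\delta\geq1/2$. By Lemma \ref{gamma}(ii) we have obtained
$$\|U|_E\|\leq9\delta\quad\mbox{and}\quad d(E)\geq\frac1{6\delta}.$$

By (\ref{codim}), intersecting these spaces $E$ with a given finite-codimensional subspace still yields spaces on which $U$ is as small, and for which $d$ is as large, as we wish. We may therefore choose finite-dimensional spaces $E_n$ satisfying (\ref{fdd}), with $d(E_n)\geq n$ and $\|U|_{E_n}\|\leq2^{-n-2}\eta$ for $n\geq 1$. Their closed span is the required $Y$. \pff

\begin{coro}\label{sum}
A $d_2$-minimal space contains a topological direct sum of two non-Hilbertian subspaces.
\end{coro}

\pf In such a space $X$ choose $(E_n)$ satisfying (\ref{fdd}) with $d(E_n)\geq n$, and let $T$ embed $X$ into the closed span of the spaces $E_{2n}$. Theorem \ref{eigen} applies to $T$ and to $-T$, with $F_n=E_{2n+1}$ and $c=1/4$. We get $\lambda,\mu>0$ and non-Hilbertian subspaces $Y,Z$ such that $\|(T-\lambda)|_Y\|$ and $\|(T+\mu)|_Z\|$ are at most $\eta=(\lambda+\mu)/4$. For $y\in Y$ and $z\in Z$,
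$$4\eta y=(T+\mu)(y+z)-(T-\lambda)y-(T+\mu)z .$$
Using $\|z\|\leq\|y\|+\|y+z\|$, we deduce that $2\eta\|y\|\leq(\|T+\mu\|+\eta)\|y+z\|$. \pff

In view of Theorem \ref{crf}(ii), it only remains to pass from an unconditional decomposition to an unconditional basis. For this step compare Section 6 of \cite{CRF}.

\begin{theo}\label{uncond}
A $d_2$-minimal space has a non-Hilbertian subspace with an unconditional basis.
\end{theo}

\pf By Theorem \ref{crf}(ii) and Corollary \ref{sum}, we may assume that our space $X$ has an unconditional finite-dimensional decomposition $(G_n)$. If some sequence of unit vectors $g_n\in G_n$ spans a non-Hilbertian space, we are done. Otherwise each such sequence, being unconditional, is equivalent to the unit vector basis of $\ell_2$. Then a series $\sum x_n$ with $x_n\in G_n$ converges exactly when $\sum\|x_n\|^2<\infty$. By the closed graph theorem we may assume that $X=(\sum G_n)_{\ell_2}$.

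By Lemma \ref{uniform}, every finite-dimensional subspace of $X$ $2C$-embeds into $G_m+\cdots+G_{m'}$ for each $m$ and some $m'$. Hence the $\ell_2$-sum of any sequence of finite-dimensional subspaces of $X$ embeds into $X$. By Kwapie\'n's theorem \cite{Kw}, $X$ fails type $2$ or cotype $2$. So there are finite families $(x_{n,i})_{i\leq k_n}$ of nonzero vectors for which the ratios
$$\Ex\Big\|\sum_i\varepsilon_ix_{n,i}\Big\|^2\Big/\sum_i\|x_{n,i}\|^2$$
tend to $\infty$ or to $0$. Let $F_n$ be the span of the $n$-th family. The $\ell_2$-sum of the spaces $L_2(\{-1,1\}^{k_n};F_n)$ embeds into $X$. In this sum the functions $\varepsilon_ix_{n,i}$ form an unconditional basic sequence whose normalization is not equivalent to the basis of $\ell_2$. Its span is therefore non-Hilbertian. \pff

\bigskip

{\em From here to the end of Proposition \ref{factor}, $X$ is a $d_2$-minimal near Hilbert space with a normalized $1$-unconditional basis $(e_i)$, and $C$ is given by Lemma \ref{uniform}.} Supports, moduli and inequalities between vectors refer to this basis. A {\em tail} of $X$ is a space $[e_i]_{i>m}$. Since $X$ does not contain $\ell_1$, the basis is shrinking.

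All tails are non-Hilbertian, so there are successive finite intervals of the basis whose spans have $d$ tending to infinity. Distributing these intervals, we obtain disjoint subsets of the basis which span non-Hilbertian spaces $X_0,X_1,X_2,\ldots$ We fix $C$-embeddings $T_j:X\to X_j$ for $j\geq1$. Note that they give an embedding of $X^4$ into $X$.

We need the Maurey--Khintchine inequality in the following form. There is $\kappa\geq1$ such that, for all $r,N\geq1$ and all families $(x_w)_{w\in[N]^r}$ in $X$,
\begin{equation}\label{khin}
\kappa^{-r}\Big\|\Big(\sum_w|x_w|^2\Big)^{\frac12}\Big\|\leq
\Ex\Big\|\sum_w\varepsilon_{1,w_1}\cdots\varepsilon_{r,w_r}x_w\Big\|\leq
\kappa^{r}\Big\|\Big(\sum_w|x_w|^2\Big)^{\frac12}\Big\| .
\end{equation}
Indeed, $X$ has cotype $3$, so it is $4$-concave with some constant $M_4$ (\cite{LT2}, Corollary 1.f.9). The random sum $f$ in (\ref{khin}) thus satisfies
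$$\big\|\,\Ex|f|\,\big\|\leq\Ex\|f\|\leq M_4\big\|(\Ex|f|^4)^{1/4}\big\|.$$
For each coordinate $g$ of $f$, iterating Khintchine's inequality gives $\|g\|_{L_4}\leq3^{r/4}\|g\|_{L_2}$, and then H\"older's inequality gives $\|g\|_{L_1}\geq3^{-r/2}\|g\|_{L_2}$. This proves (\ref{khin}).

The next proposition is in the spirit of Krivine's theorem, and of Lemberg's proof of it by approximate eigenvectors \cite{Le}. Its point is that the estimate holds for all $x\in X$ at once.

\begin{prop}\label{rows}
There is $K\geq 1$ such that, for every $N$, there are operators $S_j:X\to X_j$, $j\in[N]$, with
$$K^{-1}\|b\|_2\|x\|\leq\Big\|\sum_{j=1}^Nb_jS_jx\Big\|\leq K\|b\|_2\|x\|\qquad(b\in\R^N,\ x\in X).$$
\end{prop}

\pf Put $D_b=\sum_{j=1}^Nb_jT_j$ and $L=4C^3\kappa$. We claim that, given $b$ with $\|b\|_2=1$ and a non-Hilbertian $Y\subset X$, there is a non-Hilbertian $Z\subset Y$ such that
\begin{equation}\label{claim}
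L^{-1}\|z\|\leq\|D_bz\|\leq L\|z\|\qquad(z\in Z).
\end{equation}

Let $R:X\to Y$ be a $C$-embedding. Since $\|D_bx\|\geq\|b\|_\infty\|x\|$, the operator $RD_b|_Y$ is an isomorphic embedding of $Y$ into itself. For $x\in X_0$ and $y\in Y$ we have
$$\|Rx-RD_by\|\geq\|x-D_by\|\geq\|x\|\geq C^{-1}\|Rx\| .$$
As $RX_0$ is a non-Hilbertian subspace of $Y$, Theorem \ref{eigen} applies. It gives $\lambda>0$ and a non-Hilbertian $Z\subset Y$ on which $RD_b-\lambda$ has norm at most $\lambda/2$. Therefore
\begin{equation}\label{lambda}
\frac{\lambda}{2C}\|z\|\leq\|D_bz\|\leq2\lambda\|z\|\qquad(z\in Z).
\end{equation}

We now estimate $\lambda$ by taking powers. Let $R':X\to Z$ be a $C$-embedding. The operators $V_j=T_jR'$ are $C^2$-embeddings with disjointly supported ranges. By (\ref{lambda}), for every choice of signs and every $x\in X$,
\begin{equation}\label{signs}
\frac{\lambda}{2C}\|x\|\leq\Big\|\sum_j\pm b_jV_jx\Big\|\leq2C\lambda\|x\| .
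\end{equation}
Fix a unit vector $x$. For $w\in[N]^r$ put $x_w=b_{w_1}\cdots b_{w_r}V_{w_1}\cdots V_{w_r}x$, and let $\sigma_r=\|(\sum_w|x_w|^2)^{1/2}\|$. The random sum in (\ref{khin}) is the image of $x$ under a product of $r$ operators of the form appearing in (\ref{signs}). Hence
$$\Big(\frac{\lambda}{2C\kappa}\Big)^r\leq\sigma_r\leq(2C\kappa\lambda)^r .$$
On the other hand, the first order case of (\ref{khin}) shows that $\sigma_r$ is within a factor $\kappa$ of $\Ex\|\sum_w\varepsilon_wx_w\|$, where now all $N^r$ signs are independent. For $1<p<2<q<\infty$, type $p$ and cotype $q$ thus give positive constants $c_p,c_q$, independent of $r$, with
$$c_q\|b\|_q^r\leq\sigma_r\leq c_p\,C^{2r}\|b\|_p^r .$$
Take $r$-th roots, let $r\to\infty$, and then let $p,q\to2$. We get $(2C\kappa)^{-1}\leq\lambda\leq2C^3\kappa$, so (\ref{lambda}) implies (\ref{claim}).

Apply the claim successively to the points of a finite $(2LC\sqrt N)^{-1}$-net of the unit sphere of $\ell_2^N$. Since $\|D_b-D_{b'}\|\leq C\sqrt N\|b-b'\|_2$, the last subspace $Z$ satisfies (\ref{claim}) for all $b$ in the sphere, with $2L$ in place of $L$. Let $S_j$ be the composition of a $C$-embedding of $X$ into this $Z$ with $T_j$, and take $K=2LC$. \pff

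The operators $S_j$ need not preserve disjointness. We deal with this by means of the asymptotic game of Maurey, Milman and Tomczak-Jaegermann \cite{MMT}. Call a family of disjointly supported unit vectors $f_1,\ldots,f_n$ {\em $M$-bad} if $\|\sum a_if_i\|\notin[M^{-1},M]$ for some $a$ with $\|a\|_2=1$.

\begin{prop}\label{arrays}
There is $K_1\geq1$ with the following property. For every $M\geq1$ and every tail of $X$, there are an $M$-bad family $f_1,\ldots,f_n$ in $X$, and vectors $z_{i,w}$ ($i\in[n]$, $w\in[n^3]$) in that tail, with finite and pairwise disjoint supports, such that for all scalars $(a_i)$ and $(b_w)$,
\begin{equation}\label{array}
K_1^{-1}\|b\|_2\Big\|\sum_ia_if_i\Big\|\leq\Big\|\sum_{i,w}a_ib_wz_{i,w}\Big\|\leq K_1\|b\|_2\Big\|\sum_ia_if_i\Big\| .
\end{equation}
\end{prop}

\pf The game $G(n,M)$ has $n$ rounds. In round $i$, Player I chooses an integer $m_i$. Player II then chooses a finitely supported unit vector $f_i$, supported after $m_i$ and after her previous vectors. She wins if $f_1,\ldots,f_n$ is $M$-bad. The game has finite length, so it is determined, and there are two cases.

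Suppose first that for every $M$ there is $n$ such that II has a winning strategy in $G(n,M)$. Fix $M$, such an $n$, a winning strategy, and a tail $[e_i]_{i>p_0}$. Take $S_1,\ldots,S_N$ from Proposition \ref{rows} with $N=n^3$, and let $\eta=(2KnN)^{-1}$. In any position, the answer of II to the move $m$ tends weakly to $0$ as $m\to\infty$, and so do its images under the $S_w$. We can therefore produce a run $f_1,\ldots,f_n$ of the strategy, and integers $p_0<p_1<\cdots<p_n$, such that each $S_wf_i$ is within $\eta$ of its restriction $z_{i,w}$ to the interval $(p_{i-1},p_i]$. Since $z_{i,w}\in X_w$, these vectors are disjointly supported. Moreover
$$\Big\|\sum_{i,w}a_ib_w(z_{i,w}-S_wf_i)\Big\|\leq\eta nN\|a\|_\infty\|b\|_2\leq\frac{\|b\|_2}{2K}\Big\|\sum_ia_if_i\Big\| .$$
So (\ref{array}) holds with $K_1=2K$.

Suppose now that there is $M_0$ such that I has a winning strategy in $G(N,M_0)$ for every $N$. Given $M$, fix a finite-dimensional $F\subset X$ with $d(F)>4CM^2$, and let $r=\dim F$. We first show that every tail contains a finitely supported $M$-bad family whose length is bounded in terms of $r$.

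By Lemma \ref{uniform}, the tail contains a finitely supported $2C$-isomorphic copy of $F$. Let $u_1,\ldots,u_r$ be an Auerbach basis of this copy and $h=\sum_s|u_s|$, so that $\|h\|\leq r$. Partition the support of $h$ into sets $P$ on each of which all the functions $u_s/h$ vary by at most $1/(3r^2)$. The number of sets can be bounded in terms of $r$. Each $u_s$ is within $1/(3r)$ of the span of the vectors $h1_P$. This span therefore contains a $4C$-isomorphic copy of $F$, so its distance to Euclidean space exceeds $M^2$. Hence the normalized vectors $h1_P$ form an $M$-bad family.

For each $n$, the norms on $\R^n$ lying between $\|\cdot\|_\infty$ and $\|\cdot\|_1$ form a compact set. So one of these $M$-bad families, say $f_1,\ldots,f_n$, has a copy in every tail, where by a copy we mean finitely and disjointly supported vectors $f_i'$ with
$$\tfrac12\Big\|\sum a_if_i\Big\|\leq\Big\|\sum a_if_i'\Big\|\leq2\Big\|\sum a_if_i\Big\|\qquad(a\in\R^n).$$

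Let $N=n^3$ and fix a winning strategy for I in $G(N,M_0)$. For $w=1,\ldots,N$ in turn, choose a copy $(z_{i,w})_{i\leq n}$ in the given tail, with span $F_w$, and a finite $(2M_0N)^{-1}$-net $\mathcal N_w$ of the unit sphere of $F_w$. We take $F_w$ supported after $F_{w-1}$, and after the finitely many integers with which the strategy answers the sequences in $\mathcal N_1\times\cdots\times\mathcal N_{w-1}$. Then no sequence in $\mathcal N_1\times\cdots\times\mathcal N_N$ is $M_0$-bad. By approximation, $\|\sum_wg_w\|$ is within a factor $2M_0$ of $(\sum_w\|g_w\|^2)^{1/2}$ whenever $g_w\in F_w$. Taking $g_w=b_w\sum_ia_iz_{i,w}$ gives (\ref{array}) with $K_1=4M_0$. \pff

\bigskip

We turn to the construction of non-isomorphic subspaces. Gluing several unconditional sequences along linear forms on a plane, so that the bounded diagonal operators are almost scalar, is the method of Komorowski and Tomczak-Jaegermann \cite{KT1}. They used tensor products for this purpose in \cite{KT2}, and Anisca \cite{A1} used a scalar parameter in such a construction to distinguish complex structures. We shall need an estimate that is uniform over all spaces built with other parameters, whatever sequences they are built from. The following partition property will provide it.

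\begin{defi}
A system on a finite or countable set $I$ is a family $x=(x_k^j)_{k\in I,\,j\in[4]}$ of nonzero finitely supported vectors of $X$ such that, for each $j$, the vectors $x^j_k$, $k\in I$, are disjointly supported. If $I$ is finite and $c\in\R^I$, put $\nu_j(c)=\|\sum_kc_kx_k^j\|$. A finite system is $M$-rigid if, for every partition $I=I_1\cup I_2\cup I_3\cup I_4$ into possibly empty sets, there are $j\in[4]$ and $c$ supported in $I_j$ such that
$$\nu_j(c)>M\sum_{i\neq j}\nu_i(c).$$
\end{defi}

\begin{lemm}\label{rigid}
For every $M\geq1$, every tail of $X$ contains an $M$-rigid system.
\end{lemm}

\pf Apply Proposition \ref{arrays} with a number $M'>12K_1^2M$, and identify $[n^3]$ with $[n]^3$. Let $I=[n]^4$. For $k\in I$ put $x^j_k=z_{k_j,w}$, where $w$ is obtained from $k$ by deleting the $j$-th coordinate. Choose $a$ with $\|a\|_2=1$ such that $\rho=\|\sum a_sf_s\|$ is greater than $M'$ or less than $1/M'$. Let a partition of $I$ be given.

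Assume that $\rho>M'$, and let $f^*$ be a norming functional for $\sum a_sf_s$. By $1$-unconditionality, the numbers $\mu(s)=a_sf^*(f_s)/\rho$ are nonnegative. They define a probability on $[n]$ such that $\|\sum_{s\in S}a_sf_s\|\geq\rho\mu(S)$ for all $S\subset[n]$. Some $I_j$ has product measure at least $1/4$. By Fubini's theorem there is a line $\ell\subset I$ in the $j$-th direction such that $\{k_j:k\in\ell\cap I_j\}$ has measure at least $1/4$. Put $c_k=a_{k_j}$ on $\ell\cap I_j$ and $c_k=0$ elsewhere. By (\ref{array}), $\nu_j(c)\geq M'/(4K_1)$. For $i\neq j$ the coordinate $k_i$ is constant on $\ell$, so (\ref{array}) gives $\nu_i(c)\leq K_1\|c\|_2\leq K_1$.

Assume that $\rho<1/M'$, and use the probability $\mu(s)=a_s^2$ instead. Again some $I_j$ has product measure at least $1/4$. For a hyperplane $H=\{k:k_j=s\}$, put $c'_k=\prod_{i\neq j}a_{k_i}$ on $H$ and $c'_k=0$ elsewhere, and let $c$ be the restriction of $c'$ to $I_j$. By Fubini's theorem we may choose $H$ so that $\|c\|_2^2\geq1/4$. As $k_j$ is constant on $H$, (\ref{array}) gives $\nu_j(c)\geq1/(2K_1)$. For $i\neq j$, $c'_k$ is the product of $a_{k_i}$ and a function of the other three coordinates which has $\ell_2$-norm one. Hence $\nu_i(c)\leq\nu_i(c')\leq K_1/M'$.

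In both cases $\nu_j(c)>M\sum_{i\neq j}\nu_i(c)$. \pff

We give $\R^2$ its Euclidean norm. For $t\in[3,4]$ consider the linear forms
$$\theta^t_1(a,b)=a,\quad\theta^t_2(a,b)=b,\quad\theta^t_3(a,b)=a+b,\quad\theta^t_4(a,b)=a+tb,$$
which have norm at most $5$.

\begin{lemm}\label{plane}
Let $t\in[3,4]$, and let $\Lambda\subset[3,4]$ be a closed set not containing $t$. Let $v_j$ be a unit vector in the kernel of $\theta^t_j$. There is $\delta=\delta(t,\Lambda)\in(0,1]$ with the following properties.

(i) For every $s\in\Lambda$ and every operator $U$ on $\R^2$, there is $j\in[4]$ such that
$$|\theta^s_i(Uv_j)|\geq\delta\|\theta^s_i\circ U\|\quad\mbox{for all } i\in[4].$$

(ii) If $D_1,\ldots,D_4$ are operators on $\R^2$ with sum $\Id$, then there are $j,m\in[4]$ and a unit vector $\xi$ such that $|\theta^t_j(D_m\xi)|\geq\delta$, and such that $m=j$ or $\xi=v_j$.
\end{lemm}

\pf (i) The cross-ratio of four pairwise non-proportional forms on $\R^2$ is
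$$\frac{\det(\phi_1,\phi_4)\det(\phi_2,\phi_3)}{\det(\phi_1,\phi_3)\det(\phi_2,\phi_4)} .$$
It does not change when the forms are rescaled or composed with a common invertible operator. For $(\theta^s_j)_j$ it equals $s$. After a permutation of these forms it equals one of
$$s,\quad\frac1s,\quad1-s,\quad\frac1{1-s},\quad\frac s{s-1},\quad\frac{s-1}s ,$$
and for $s\in[3,4]$ the last five numbers are at most $3/2$.

If (i) fails for every $\delta$, there are $s_n\in\Lambda$, operators $U_n$ and maps $\pi_n:[4]\to[4]$ such that the forms $\phi_{n,j}=\theta^{s_n}_{\pi_n(j)}\circ U_n$ satisfy $|\phi_{n,j}(v_j)|<\|\phi_{n,j}\|/n$. These forms are nonzero, and after rescaling they converge to $\theta^t_j$. So for large $n$ they are pairwise non-proportional, which forces $U_n$ to be invertible and $\pi_n$ to be a permutation. Their cross-ratio then lies in the closed set $\Lambda\cup(-\infty,3/2]$ and converges to $t$, a contradiction.

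(ii) The maximum of the numbers $\|\theta^t_j\circ D_j\|$ and $|\theta^t_j(D_mv_j)|$, over $j,m\in[4]$, is a seminorm on the space of all quadruples of operators. Suppose it vanishes. Then each $D_m$ has four distinct invariant lines, so it is a scalar, and $\theta^t_m\circ D_m=0$ shows that $D_m=0$. The seminorm is thus a norm on a finite-dimensional space, and it dominates a positive multiple of $\|D_1+\cdots+D_4\|$. \pff

Let $x$ be a system on $I$ and let $\tau:I\to[3,4]$. We denote by $W(x,\tau)$ the space of families $u=(u(k))_{k\in I}$ of vectors of $\R^2$ for which the four series
$$J_ju=\sum_{k\in I}\theta_j^{\tau(k)}(u(k))\,x^j_k\qquad(j\in[4])$$
converge, with the norm $\|u\|=\sum_j\|J_ju\|$. The map $(J_1,\ldots,J_4)$ identifies $W(x,\tau)$ with a closed subspace of $X^4$, finite-dimensional if $I$ is finite. The coordinate planes form a $1$-unconditional decomposition of it. We write $\iota_kv$ for the family equal to $v$ at $k$ and to $0$ elsewhere.

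\begin{prop}\label{factor}
Let $t,\Lambda,\delta$ be as in Lemma \ref{plane}. Let $E=W(x,t)$, where $x$ is an $M$-rigid system and the parameter is constantly $t$. Let $W=W(y,\tau)$, where $y$ is any system and $\tau$ takes its values in $\Lambda$. If $A:E\to W$ and $B:W\to E$ are bounded operators with $BA=\Id_E$, then
$$\|A\|\|B\|\geq\frac{\delta^2M}{5\kappa^2}.$$
\end{prop}

\pf Let $I$ and $I'$ be the index sets of $x$ and $y$. For $k\in I$ and $l\in I'$, let $A_{lk}$ and $B_{kl}$ be the matrix entries of $A$ and $B$, which are operators on $\R^2$. For each $k$ we have $\sum_lB_{kl}A_{lk}=\Id$, and the series converges unconditionally. Let $j(k,l)$ be given by Lemma \ref{plane}(i) for $s=\tau(l)$ and $U=A_{lk}$, and put
$$D_{k,m}=\sum_{l:\ j(k,l)=m}B_{kl}A_{lk}\qquad(m\in[4]).$$
By Lemma \ref{plane}(ii) there are $j_k,m_k\in[4]$ and a unit vector $\xi_k$ such that
\begin{equation}\label{choice}
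|\theta^t_{j_k}(D_{k,m_k}\xi_k)|\geq\delta,\quad\mbox{and either } m_k=j_k\mbox{ or }\xi_k=v_{j_k}.
\end{equation}
Apply rigidity to the sets $I_j=\{k:j_k=j\}$. We obtain $j$ and a nonzero $c$ supported in $I_j$ with $\sum_{i\neq j}\nu_i(c)<\nu_j(c)/M$. From now on $k$ ranges over $I_j$.

Put $u_k=c_k\iota_kv_j\in E$. Let $w_k\in W$ be the restriction of $A(c_k\iota_k\xi_k)$ to the set $\{l:j(k,l)=m_k\}$. We claim that, coordinatewise in $X$,
\begin{equation}\label{domin}
|J_iw_k|\leq\delta^{-1}|J_iAu_k|\qquad(i\in[4]).
\end{equation}
If $\xi_k=v_j$, then $w_k$ is a restriction of $Au_k$ and this is clear. Otherwise $m_k=j$, and each $l$ with $j(k,l)=j$ satisfies
$$|\theta_i^{\tau(l)}(A_{lk}\xi_k)|\leq\|\theta_i^{\tau(l)}\circ A_{lk}\|\leq\delta^{-1}|\theta_i^{\tau(l)}(A_{lk}v_j)| .$$
This proves (\ref{domin}), since the vectors $y^i_l$, $l\in I'$, are disjointly supported.

Combine (\ref{domin}) with (\ref{khin}) for $r=1$, and sum over $i$. Since $\theta^t_j(v_j)=0$, we get
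\begin{equation}\label{upper}
\Ex\Big\|\sum_k\varepsilon_kw_k\Big\|\leq\frac{\kappa^2}{\delta}\,\Ex\Big\|\sum_k\varepsilon_kAu_k\Big\|
\leq\frac{5\kappa^2}{\delta}\|A\|\sum_{i\neq j}\nu_i(c)\leq\frac{5\kappa^2}{\delta M}\|A\|\,\nu_j(c).
\end{equation}

Let $\Delta_\varepsilon$ be the contraction on $E$ which multiplies the $k$-th coordinate by $\varepsilon_k$ for $k\in I_j$, and the other coordinates by $0$. The $k$-th coordinate of $Bw_k$ is $c_kD_{k,m_k}\xi_k$, so
$$\Ex\,\Delta_\varepsilon B\Big(\sum_k\varepsilon_kw_k\Big)=\sum_kc_k\,\iota_kD_{k,m_k}\xi_k .$$
By (\ref{choice}), the image of this vector under $J_j$ has norm at least $\delta\nu_j(c)$. Hence $\delta\nu_j(c)\leq\|B\|\,\Ex\|\sum_k\varepsilon_kw_k\|$, and (\ref{upper}) finishes the proof. \pff

\begin{theo}\label{minerg}
A $d_2$-minimal near Hilbert space is ergodic.
\end{theo}

\pf By Theorem \ref{uncond}, after passing to a subspace and renorming, we may assume that the space is an $X$ as above. For $n\geq1$ let
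$$t_n=3+\frac1n,\qquad\Lambda_n=\{3\}\cup\{t_m:m\neq n\},\qquad M_n=\frac{5\kappa^2n}{\delta(t_n,\Lambda_n)^2}.$$
The set $\Lambda_n$ is closed and does not contain $t_n$. By Lemma \ref{rigid} there are $M_n$-rigid systems $x^{(n)}$ on disjoint index sets $I^{(n)}$, each system being supported after the preceding one. Their union $y$ is a system. For $\alpha\in\{0,1\}^{\N}$, let $\tau_\alpha$ be equal to $3+\alpha(n)/n$ on $I^{(n)}$, and put
$$W_\alpha=W(y,\tau_\alpha)\subset X^4 .$$
This space is the closed span of a sequence of vectors, each of which depends continuously on $\alpha$. So $\{\alpha:W_\alpha\cap O\neq\emptyset\}$ is open for every open $O$, and the map $\alpha\mapsto W_\alpha$ is Borel.

If $\alpha E_0\beta$, then $W_\alpha$ and $W_\beta$ have a common subspace of the same finite codimension in both. They are therefore isomorphic.

If $\alpha$ and $\beta$ are not $E_0$-related, we may assume by symmetry that $\alpha(n)=1$ and $\beta(n)=0$ for infinitely many $n$. For such an $n$, the space $E_n=W(x^{(n)},t_n)$ is the range of a norm one projection $P_n$ on $W_\alpha$, while $\tau_\beta$ takes its values in $\Lambda_n$. Suppose $T:W_\alpha\to W_\beta$ is an isomorphism. Proposition \ref{factor}, applied to $A=T|_{E_n}$ and $B=P_nT^{-1}$, gives $\|T\|\|T^{-1}\|\geq n$. This cannot hold for infinitely many $n$.

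Thus $X^4$ is ergodic. As it embeds into $X$, so is $X$. \pff

We can now prove the conjecture.

\begin{theo}\label{main}
A separable Banach space is ergodic if and only if it is not isomorphic to $\ell_2$.
\end{theo}

\pf All subspaces of $\ell_2$ are isomorphic, so $\ell_2$ is not ergodic. Suppose that $X$ is separable, non-Hilbertian and non-ergodic. By Theorem \ref{crf}(i) it has a $d_2$-minimal subspace $Y$. Then $Y$ is non-ergodic, and so it is near Hilbert by Theorem \ref{cuellar}. This contradicts Theorem \ref{minerg}. \pff

Every non-Hilbertian space has a separable non-Hilbertian subspace. We therefore obtain the answers to the questions of Godefroy and Johnson.

\begin{coro}
Every non-Hilbertian Banach space has continuum many pairwise non-isomorphic separable subspaces. In particular, the number of isomorphism classes of subspaces of a separable Banach space is either $1$ or $2^{\aleph_0}$.
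\end{coro}

\bigskip

We have used real scalars in order to quote \cite{CRF} as it is written. Its authors note that their results transpose to the complex case, and the arguments given here apply equally to complex spaces, with the same real numbers $\lambda$ and $t$.

The construction of the spaces $W_\alpha$ should not be expected to work inside every non-Hilbertian space. Casazza and Kalton \cite{CK} found a non-Hilbertian space in which every subspace with an unconditional decomposition into planes has an unconditional basis. Likewise the method of \cite{C}, which produces subspaces without the approximation property, cannot reach the spaces of Johnson and Szankowski \cite{JS}, all of whose subspaces have that property. It is the reduction to $d_2$-minimal spaces that supplies the operators to which Theorem \ref{eigen} is applied. We do not know whether a $d_2$-minimal near Hilbert space exists.

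Finally, Theorem \ref{main} gives a lower bound for the complexity of isomorphism and does not determine it. Isomorphism between arbitrary separable Banach spaces is a complete analytic equivalence relation \cite{FLR}. We do not know whether this remains true among the subspaces of every separable non-Hilbertian space.

\end{document}
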